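\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{K-area and the strong Novikov conjecture beyond degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For the maximal $C^*$-algebra of an arbitrary group, the strong Novikov conjecture is known on classes detected by products of real cohomology classes of degree at most two. For the reduced algebra it has recently been disproved, already in degree two.

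We prove two theorems which hold for every countable group. For the maximal algebra, the factors may have coefficients in unitary representations or in probability measure preserving actions. For the reduced algebra the same is true if the factors grow subexponentially, and in that case one of them may have degree three. In particular, every three-dimensional homology class of positive simplicial norm has infinite $K$-area and survives in the $K$-theory of the reduced group $C^*$-algebra. We also show that closed oriented aspherical four-manifolds of positive Euler characteristic have infinite $K$-area.
\end{abstract}

\maketitle

\section{Introduction and summary}

How much of the topology of a closed manifold can be seen by twisting elliptic operators with bundles of small curvature? Gromov introduced $K$-area \cite{Gr96} to measure this. Hanke \cite{Ha} extended the notion to bundles of Hilbert modules and proved that a $K$-homology class of infinite $K$-area has non-zero image under the assembly map for the maximal group $C^*$-algebra. His paper ends with two questions. The first \cite[Question 5.6]{Ha} asks whether the fundamental class of an essential manifold can have finite $K$-area. The second \cite[Question 6.2]{Ha} asks whether the maximal algebra can be replaced by the reduced one. Both concern the strong Novikov conjecture, which asserts the rational injectivity of the maps
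\[
 \mu_{max}:K_*(BG)\to K_*(C^*_{max}G),\qquad \mu_{red}:K_*(BG)\to K_*(C^*_{red}G).
\]

Much has changed in 2026. Positive scalar curvature is now known to force rational inessentiality \cite{OA1} and the vanishing of all higher $\hat A$-genera of spin manifolds \cite{MWXYZ}. The proofs deform the metric and give no information on the assembly maps. On the other hand, OpenAI \cite{OA2} constructed a group for which $\mu_{red}$ kills a class that pairs non-trivially with a cohomology class of degree two; see also \cite[Section 9.4.2]{Xie}. This answers the second question in the negative. As far as we know, the conjecture for $\mu_{max}$ is open. Thus there are two problems: to enlarge the range in which $\mu_{max}$ is injective, and to find out what remains true for $\mu_{red}$.

Most known cases rest on a hypothesis on the group, such as a good action or embedding, or the rapid decay property used by Connes and Moscovici \cite{CM}. The main result which needs no such hypothesis is due to Hanke and Schick \cite{HS}, following work on higher signatures by Connes, Gromov and Moscovici \cite{CGM} and Mathai \cite{Ma}. It says that $\mu_{max}$ is non-zero on every class detected by the subring of $H^*(G;\Q)$ generated in degrees at most two. A version for certain exotic completions was obtained in \cite{ABES}. For cocycles of degree two with bounded primitives, the twisting argument behind these results goes back to Gromov \cite{Gr91} and also works in the regular representation. The restriction to degree two comes from the method, since it is in this degree that a real cocycle deforms the group algebra.

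We go beyond this restriction in two ways.

Our first result, Theorem \ref{max}, concerns $\mu_{max}$. It allows the factors of degree at most two to take values in the random variables of a probability measure preserving action, and then takes the expectation of their product. This covers, for instance, all classes
\[
 \langle a\cup b\rangle\in H^4(G;\R),\qquad a,b\in H^2(G;V),
\]
where $V$ is any orthogonal representation on a Hilbert space. Such classes can be non-zero when $H^1(G;\R)=H^2(G;\R)=0$. The curvature of the corresponding twist is small only outside a set of small measure, and the point is that this suffices.

Our second result, Theorem \ref{red}, concerns $\mu_{red}$. It gives the same conclusion for the reduced algebra provided the cocycles grow subexponentially, and it allows one factor of {\em degree three}. By the example of \cite{OA2}, the growth condition cannot be omitted. A special case, Corollary \ref{norm}, says that $\mu_{red}$ is non-zero on every class detected by a bounded cohomology class of degree at most three, for every group. In \cite{CM} bounded classes are treated in all degrees, but under the assumption of rapid decay. We know of no earlier result of this kind in degree three for arbitrary groups.

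The proof of Theorem \ref{red} does not extend a cyclic cocycle to a smooth subalgebra. It uses the fact that the Chern character of degree three of an invertible element contains the inverse only twice, so that it can be estimated by the Cauchy--Schwarz inequality. We do not have such an estimate for the chain which expresses homotopy invariance, and we replace that chain by the Schwarz lemma.

Section \ref{four} contains applications. A closed oriented aspherical four-manifold has infinite $K$-area if its Euler characteristic is positive. Together with \cite{OA3}, our results settle Hanke's first question for these manifolds, except when all finite covers have the rational homology of $S^1\times S^3$. Under polynomial isoperimetric inequalities, we obtain the strong Novikov conjecture for the reduced algebra for all groups of aspherical four-manifolds and of finite aspherical three-complexes.

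We do not settle Hanke's first question in general, and we do not treat arbitrary bounded classes of degree four or more.

\section{Index classes and group cocycles}\label{index}

All groups are countable, and all manifolds are closed, smooth and connected. We write $C^*G$ and $\mu$ when a statement applies to both completions, and we use the same letter $\mu$ after tensoring with $\Q$. A class $c\in H^*(G;\R)$ {\em detects} $x\in K_*(BG)\otimes\Q$ if $\langle c,\ch x\rangle\neq0$.

For a manifold $M$, let $\alpha$ be the composition of $\mu$ with the map $K_*(M)\to K_*(B\pi_1(M))$. A class $h\in K_0(M)\otimes\Q$ has {\em infinite $K$-area} \cite[Definition 3.5]{Ha} if it pairs non-trivially with bundles of finitely generated Hilbert modules whose holonomy, at a fixed scale, is arbitrarily close to the identity. Homology classes are treated by means of the Chern character, and odd classes by multiplying with a circle. By \cite[Theorem 3.9]{Ha}, infinite $K$-area implies $\alpha_{max}(h)\ne0$. The converse holds because the Mishchenko--Fomenko bundle is flat. Hence
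\begin{equation}\label{karea}
 \alpha_{red}(h)\neq0\quad\Longrightarrow\quad\alpha_{max}(h)\neq0\quad\Longleftrightarrow\quad h\text{ has infinite $K$-area}.
\end{equation}

Let $I\subset\R[G]$ be the span of the differences $[x,y]=y-x$, where $x,y\in G$. A {\em cocycle} of degree $j$ with values in a real $G$-module $V$ is an equivariant linear map $c:\bigwedge^jI\to V$. Setting
\[
 c(x_0,\dots,x_j)=c\big([x_0,x_1]\wedge\dots\wedge[x_{j-1},x_j]\big)
\]
identifies these maps with the alternating homogeneous cocycles of group cohomology. They are constant differential forms on the simplex with vertex set $G$. Their wedge product, defined by the usual sum over shuffles, represents the cup product up to a positive factor.

Suppose that $G$ acts on a probability space $(X,\nu)$, preserving $\nu$. Let $L=\bigcap_{p<\infty}L^p(X;\R)$, and let $\E:L\to\R$ be the expectation. A cocycle with values in the algebra $L$ is called a {\em random cocycle}. Real cocycles are the case where $X$ is a point.

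\begin{defn}\label{classes}
A random cocycle $c$ has {\em subexponential growth} if, for every finite $S\subset G$, every $p<\infty$ and every $\epsilon>0$,
\[
 \max\{\|c(x_0,\dots,x_j)\|_p : x_0,\dots,x_j\in S^r\}=O(e^{\epsilon r})\qquad(r\to\infty).
\]
Consider the classes in $H^*(G;\R)$ represented by cocycles of the form
\begin{equation}\label{product}
 \E(\omega_1\wedge\dots\wedge\omega_l),\qquad l\geq0,
\end{equation}
where the $\omega_i$ are random cocycles for a common action on a probability space.
\begin{itemize}
\item $\cP^*(G)$ is the span of those classes for which all $\omega_i$ have degree one or two.
\item $\cS^*(G)$ is the span of those classes for which all $\omega_i$ have subexponential growth and degree one, two or three, with at most one of them of degree three.
\end{itemize}
\end{defn}

Taking products of probability spaces shows that $\cP^*(G)$ is a ring. It contains the subring considered in \cite{HS}.

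\begin{ex}\label{gauss}
Let $V$ be a separable real Hilbert space with an orthogonal $G$-action. The Gaussian construction gives a measure preserving action and an equivariant linear map $\xi:V\to L$ with $\E(\xi(v)\xi(v'))=\langle v,v'\rangle$ and $\|\xi(v)\|_p=C_p\|v\|$. For $V$-valued cocycles $a,b$ we get
\[
 \langle a\wedge b\rangle=\E(\xi(a)\wedge\xi(b)).
\]
If $a$ and $b$ have degree one or two, this class lies in $\cP^*(G)$. If, in addition, their norms grow subexponentially, it lies in $\cS^*(G)$.
\end{ex}

We next describe the index pairing. Let $H$ be a separable infinite dimensional complex Hilbert space, and let $\cL\subset\cK\subset B(H)$ be the trace class and the compact operators. For a group $\Gamma$ acting on $(X,\nu)$, let $\cA$ be the graded algebra of kernels
\[
 a:\Gamma\times\Gamma\to{\textstyle\bigwedge^*}I\otimes L\otimes B(H),\qquad a(\gamma x,\gamma y)=\gamma\cdot a(x,y),
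\]
such that $a(1,y)=0$ for all but finitely many $y$. The product is matrix multiplication. The group ring $B(H)[\Gamma]$ is contained in $\cA$ through $a(x,y)=a_{x^{-1}y}$, and its action on $\ell^2(\Gamma;H)$ gives the reduced norm.

Since $[x,y]+[y,y']=[x,y']$, the formula
\[
 (da)(x,y)=[x,y]\wedge a(x,y)
\]
defines a graded derivation with $d^2=0$. For a random cocycle $c$ of degree $j$, and a kernel $a$ of degree $j$ with trace class entries, put
\[
 \tau_c(a)=\E\,c\big(\tr a(1,1)\big).
\]
Then $\tau_c(da)=0$. Equivariance and the invariance of $\nu$ show that $\tau_c$ is a graded trace. For real $c$, the functional $\tau_c(a_0\,da_1\cdots da_j)$ is, up to sign, the usual cyclic cocycle associated with $c$.

We use the following form of the higher index theorem of Connes and Moscovici \cite[Section 5]{CM}; see also \cite[Chapter III.4]{Co}. It applies to all classes in $K_0(BG)$, since these are represented by twisted Dirac operators on closed spin$^c$ manifolds \cite{BD}.

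\begin{thm}[\cite{CM}]\label{cm}
For $x\in K_0(BG)$ there are a projection $P_0\in B(H)$ and an idempotent $P\in P_0+\cL[G]$ with the following properties. For either completion, $[P]-[P_0]\in K_0(C^*G\otimes\cK)$ equals $\mu(x)$. For every real cocycle $c$ of degree $2q>0$,
\[
 \tau_c\big(P(dP)^{2q}\big)=\kappa_q\langle c,\ch x\rangle,
\]
where $\kappa_q\neq0$ does not depend on $c$.
\end{thm}

By a {\em unit} we mean an element $u\in1+\cL[\Gamma]$ which has an inverse in $1+\cL[\Gamma]$. A {\em contraction} of $u$ in $C^*\Gamma$ is a polynomial $u(z)$ with values in $1+\cL[\Gamma]$ such that $u(0)=1$, $u(1)=u$, and $u(z)$ is invertible in $(C^*\Gamma\otimes\cK)^+$ for $z\in[0,1]$. A contraction exists whenever the class of $u$ in $K_1(C^*\Gamma)$ vanishes. Indeed, $C^*\Gamma\otimes\cK$ is stable, so there is a path of invertibles from $1$ to $u$, and it can be approximated by a polynomial with the same endpoints.

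\begin{prop}\label{reduce}
Let $x\in K_*(BG)\otimes\Q$. Assume that one of the following holds.
\begin{enumerate}
\item[(a)] $\mu_{max}(x)=0$, and $x$ is detected by a class in $\cP^*(G)$.
\item[(b)] $\mu_{red}(x)=0$, and $x$ is detected by a class in $\cS^*(G)$.
\end{enumerate}
Then there are a group $\Gamma$, a unit $u$ with a contraction in the corresponding completion of $\Gamma$, random cocycles $c$ and $\omega$ of degrees $j$ and $2$, and $k\geq1$ such that
\[
 \tau_{c\wedge\omega^k}\big((u^{-1}du)^{j+2k}\big)\neq0 .
\]
In case {\rm(a)}, $j=1$ and $c$ is real. In case {\rm(b)}, $j=3$ and both $c$ and $\omega$ have subexponential growth.
\end{prop}

\begin{proof}
We may assume that $x$ is an integral class of pure parity, that $\mu(x)=0$ integrally, and that $x$ is detected by a single product \eqref{product}.

By {\em adding a circle} we mean replacing $G$ by $G\times\Z$, $x$ by $x\times[S^1]$, and the product by its wedge with the cocycle $\eta$ of degree one given by the projection to $\Z$. The new factor $\Z$ acts trivially on $X$. The new class is again killed by $\mu$ and detected by the new product, and $\eta$ has linear growth.

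Add a circle for every factor of degree one, and combine the two into a factor of degree two. Add two more circles and combine them in the same way, so that the product has positive degree. In case (b), if there is no factor of degree three, add three circles and combine them into one. Still in case (b), add one further circle, with cocycle $\eta_1$. In both cases $x$ is now even and is detected by a product $c'$ of degree $2q>0$.

Take $P$ and $P_0$ from Theorem \ref{cm}. Let $\Gamma=G\times\Z$, let $g$ be the generator of this last factor and $\eta$ its cocycle, and put
\[
 u_1=1+(g-1)P,\qquad u_0=1+(g-1)P_0,\qquad u=u_1u_0^{-1}.
\]
The inverses of $u_1$ and $u_0$ are obtained by replacing $g$ with $g^{-1}$, so $u$ is a unit. Its $K_1$-class is the image of $\mu(x)$ under the Bott map. Hence $u$ has a contraction.

Let $d'$ be the differential formed with the $G$-components only, and let $D=g\,\partial/\partial g$. We have
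\[
 u^{-1}Du=u_0(P-P_0)u_0^{-1},\qquad u^{-1}d'u=u_0(u_1^{-1}d'u_1)u_0^{-1}.
\]
From $d'P\cdot P=(1-P)\,d'P$ we get $(u_1^{-1}d'u_1)^2=(g-2+g^{-1})(d'P)^2$. The shuffle formula and the trace property now give
\[
\begin{split}
 \tau_{c'\wedge\eta}\big((u^{-1}du)^{2q+1}\big)
 &=(2q+1)\,\tau_{c'}\big(u^{-1}Du\,(u^{-1}d'u)^{2q}\big)\\
 &=(2q+1)(-1)^q\binom{2q}{q}\,\tau_{c'}\big((P-P_0)(d'P)^{2q}\big).
\end{split}
\]
The term $P_0(d'P)^{2q}$ is exact and contributes zero. So this number is non-zero by Theorem \ref{cm}.

Up to sign, $c'\wedge\eta=\E(c\wedge\omega_1\wedge\dots\wedge\omega_k)$ with all $\omega_i$ of degree two. In case (a) we take $c=\eta$. In case (b) we take for $c$ the factor of degree three, and $\eta_1\wedge\eta$ is one of the $\omega_i$. The $\omega_i$ commute, so their product is a linear combination of powers $\omega^k$ with $\omega$ in their span. One of these powers has the required property.
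\end{proof}

\section{Twisting by a random cocycle}\label{twist}

Fix a random cocycle $\omega$ of degree two on $\Gamma$. On $\cA[[t]]$ define
\begin{equation}\label{star}
 (a*b)(x,y')=\sum_ye^{t\omega(x,y,y')}a(x,y)\,b(y,y').
\end{equation}
If we put
\begin{equation}\label{gauge}
 \tilde a(x,y)=e^{t\omega(1,x,y)}a(x,y),
\end{equation}
then the cocycle identity shows that $\widetilde{a*b}$ is the ordinary matrix product of $\tilde a$ and $\tilde b$. Also $\tilde a(1,1)=a(1,1)$. In particular, $*$ is associative. The map $d$ is still a derivation. Since $\omega(1,y,1)=0$, every $\tau_c$ is still a graded trace. In this section products are twisted unless we say otherwise, and we omit the symbol $*$.

A unit $u$ remains invertible in $\cA[[t]]$, because it is invertible modulo $t$. Let $v$ be its inverse, and put
\[
 \theta=v\,du,\qquad\nabla a=da+[\theta,a]=v\,d(uav)\,u,
\]
where the commutator is graded. Then $\nabla$ is a graded derivation, $\nabla^2=0$ and $\tau_c\circ\nabla=0$. From $d\theta=-\theta^2$ we get
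\begin{equation}\label{nabla}
 \nabla(\theta^p)=\theta^{p+1}\ \text{ for odd }p,\qquad\nabla(\theta^p)=0\ \text{ for even }p.
\end{equation}

\begin{lem}\label{formal}
Let $u(z)$ be a polynomial with values in $1+\cL[\Gamma]$ and $u(0)=1$, and form $\theta$ in $\cA[[t,z]]$. Then $\tau_c(\theta^j)=0$ for every random cocycle $c$ of odd degree $j$.
\end{lem}

\begin{proof}
With $\gamma=v\,\partial_zu$ we have $\partial_z\theta=\nabla\gamma$. Hence $\partial_z\tau_c(\theta^j)=j\,\tau_c(\nabla(\gamma\theta^{j-1}))=0$. At $z=0$ we have $\theta=0$.
\end{proof}

The next identity trades a factor $\omega$ for a derivative in $t$. It is a version of the generalized St\v{r}eda formula of solid state physics \cite{PS}, and it may be seen as an instance of Getzler's Gauss--Manin connection \cite{Ge}. We prove it in the form we need.

\begin{prop}\label{streda}
For a unit $u$ and a random cocycle $c$ of odd degree $j$,
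\[
 \partial_t\,\tau_c(\theta^j)=\frac1{j+2}\,\tau_{c\wedge\omega}(\theta^{j+2}).
\]
Consequently, the coefficient of $t^k$ in $\tau_c(\theta^j)$ is a positive multiple of the untwisted pairing $\tau_{c\wedge\omega^k}((u^{-1}du)^{j+2k})$.
\end{prop}

\begin{proof}
Tensor the coefficients with the symmetric algebra of $I\oplus I$, placed in degree zero. For $i=1,2$, let $D_i$ multiply $a(x,y)$ by $[x,y]$ in the $i$-th copy of $I$. These are derivations which commute with each other and with $d$. Put $\Theta_i=v\,D_iu$. Differentiating $\theta$ and $\Theta_i$ gives
\[
 D_i\theta=\nabla\Theta_i,\qquad\nabla D_i\theta=0 .
\]

Let $F$ be an expression of degree $j$ in which each of the indices $1,2$ occurs once. Write $\langle F\rangle$ for the result of applying $\omega$ to the two additional factors $I$, and then applying $\tau_c$. This functional vanishes on the images of $\nabla$ and $D_i$. It changes sign when the two indices are exchanged. It is invariant under cyclic permutations, without signs, because $j$ is odd. Define
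\[
 T_p=\langle D_1\theta\,\theta^pD_2\theta\,\theta^{j-2-p}\rangle,\qquad
 B_p=\langle\Theta_1\theta^pD_2\theta\,\theta^{j-1-p}\rangle,\qquad
 E_p=\langle\Theta_1\theta^p\Theta_2\theta^{j-p}\rangle,
\]
for those $p$ for which the exponents are non-negative. Note that $E_{j-p}=-E_p$.

By \eqref{star}, differentiating a product $ab$ in $t$ produces, besides the Leibniz terms, the term $D_1a\,D_2b$ contracted with $\omega$. Applied to $u\theta=du$, this shows that $\partial_t\theta$ is the contraction of $-\Theta_1D_2\theta$. In $\theta^j$ there are $j-1-p$ pairs of factors with $p$ factors between them. Therefore
\[
 \partial_t\tau_c(\theta^j)=-jB_0+\sum_{p=0}^{j-2}(j-1-p)\,T_p .
\]
The equation $\langle\nabla(\Theta_1\theta^pD_2\theta\,\theta^{j-2-p})\rangle=0$ and \eqref{nabla} give $T_p=B_p$ for even $p$, and $T_p=-B_{p+1}$ for odd $p$. Substituting these, we obtain
\begin{equation}\label{even}
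 \partial_t\tau_c(\theta^j)=-\sum_{p\text{ even}}B_p .
\end{equation}

Next, $D_2\Theta_1=-\Theta_2\Theta_1+v\,D_2D_1u$, and the last term is symmetric in the two indices. Thus $\langle D_2(\Theta_1\theta^j)\rangle=0$ yields
\[
 \sum_{p=0}^{j-1}B_p=\langle\Theta_2\Theta_1\theta^j\rangle=-E_0 .
\]
For odd $p$, the equation $\langle\nabla(\Theta_1\theta^p\Theta_2\theta^{j-1-p})\rangle=0$ reads $B_p+B_{j-1-p}=E_{p+1}-E_p$. Inserting the last two facts in \eqref{even}, we find
\[
 \partial_t\tau_c(\theta^j)=E_0+\frac12\sum_{\substack{1\le p\le j-2\\ p\text{ odd}}}(E_{p+1}-E_p)=\frac12\sum_{p=0}^j(-1)^pE_p .
\]

On the other hand, in $\tau_{c\wedge\omega}(\theta^{j+2})$ the form $\omega$ is applied to a pair of factors $du$. There are $j+1-p$ pairs with $p$ factors $\theta$ between them, and the shuffle sign of such a pair is $(-1)^p$. Using $E_{j-p}=-E_p$ once more,
\[
 \tau_{c\wedge\omega}(\theta^{j+2})=\sum_{p=0}^j(j+1-p)(-1)^pE_p=\frac{j+2}2\sum_{p=0}^j(-1)^pE_p .
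\]
This proves the formula. The last assertion follows by applying it $k$ times and setting $t=0$.
\end{proof}

\section{The strong Novikov conjecture}\label{novikov}

\begin{thm}\label{max}
Let $G$ be a countable group. If $x\in K_*(BG)\otimes\Q$ is detected by a class in $\cP^*(G)$, then
\[
 \mu_{max}(x)\neq0\in K_*(C^*_{max}G)\otimes\Q .
\]
\end{thm}

When $X$ is a point, this is the theorem of \cite{HS}. By \eqref{karea} we obtain the following.

\begin{cor}\label{maxcor}
Let $M$ be a manifold. A class in $H_*(M;\Q)$ which pairs non-trivially with the pull-back of a class in $\cP^*(\pi_1(M))$ has infinite $K$-area. If $M$ is spin and this applies to its fundamental class, then its Rosenberg index in $K_*(C^*_{max}\pi_1(M))$ is non-zero.
\end{cor}

A random cocycle need not be essentially bounded, so the twist by $e^{it\omega}$ need not be small in norm for any $t\ne0$. We shall use the fact that estimates in the maximal norm have finite certificates. They therefore persist in every region where the twist is small.

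Suppose that Theorem \ref{max} fails, and take $\Gamma$, $u$, $u(z)$, $c$, $\omega$ and $k$ from Proposition \ref{reduce}(a). Choose a polynomial $w(z)$ with values in $1+\cL[\Gamma]$ such that $w(0)=1$, $w(1)=u^{-1}$, and
\[
 \|1-w(z)u(z)\|_{max}<\tfrac14,\qquad\|1-u(z)w(z)\|_{max}<\tfrac14\qquad(z\in[0,1]).
\]

In the next lemma, $\sigma$ is any real linear form on $\bigwedge^2I$, not necessarily invariant. For $a\in B(H)[\Gamma]$, we write $\hat a$ for the operator on $\ell^2(\Gamma;H)$ with kernel $e^{i\sigma(1,x,y)}a(x,y)$.

\begin{lem}\label{local}
There are a finite set $S\subset\Gamma$ and $\delta>0$ with the following property. Let $\xi\in\ell^2(\Gamma;H)$, and assume that $|\sigma(x,y,y')|\le\delta$ whenever $\xi(x)\neq0$ and $y,y'\in xS$. Then for all $z\in[0,1]$,
\[
 \|(1-\hat w(z)\hat u(z))\xi\|\le\tfrac12\|\xi\|,\qquad\|(1-\hat u(z)\hat w(z))\xi\|\le\tfrac12\|\xi\| .
\]
\end{lem}

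\begin{proof}
Write $|a|_1=\sum_\gamma\|a_\gamma\|$. We have $\|\hat a\|\le|a|_1$ and $(\hat a)^*=\widehat{a^*}$. If $S$ is large enough in terms of the supports of $a$ and $b$, the cocycle identity gives
\begin{equation}\label{almost}
 \|(\hat a\hat b-\widehat{ab})\xi\|\le\delta\,|a|_1|b|_1\|\xi\| .
\end{equation}

Fix $z$ and put $a=1-w(z)u(z)$. Its coefficients are compact. So there are a finite dimensional subspace $\C^n\subset H$ and $a_0\in M_n(\C[\Gamma])$ with $|a-a_0|_1<1/20$. Then $\|a_0\|_{max}<1/3$. A self-adjoint element of $M_n(\C[\Gamma])$ which is positive and invertible in $M_n(C^*_{max}\Gamma)$ is a finite sum of hermitian squares; see \cite[Theorem 1]{Oz}. Hence
\[
 \tfrac19-a_0^*a_0=\sum_lb_l^*b_l\qquad\text{with }b_l\in M_n(\C[\Gamma]).
\]
Applying \eqref{almost} to each product, we get $\|\hat a_0\xi\|^2\le(1/9+C\delta)\|\xi\|^2$, where $C$ depends only on $a_0$ and the $b_l$.

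One more application of \eqref{almost} shows that $\|(1-\hat w(z)\hat u(z))\xi\|\le0.45\,\|\xi\|$ for large $S$ and small $\delta$. By continuity in the norm $|\cdot|_1$, the bound $1/2$ holds in a neighbourhood of $z$, uniformly in $\sigma$. The other inequality is proved in the same way, and $[0,1]$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{max}]
Enlarge $S$ so that it is symmetric and contains $1$, the supports of all $u(z)$ and $w(z)$, and the products of any two elements of these supports. Constants denoted by $C$ are independent of $t$ and $z$.

For small real $t>0$, we give $\cA$ the product \eqref{star} with $e^{it\omega}$ in place of $e^{t\omega}$. The transformation \eqref{gauge} turns an element of degree zero, at almost every point of $X$, into an operator on $\ell^2(\Gamma;H)$. For $u(z)$ and $w(z)$ these are the operators of Lemma \ref{local} with $\sigma=t\omega$. Let $D$ be the derivation which multiplies $a(x,y)$ by $c(x,y)$, and put $\tau(a)=\E\tr a(1,1)$.

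Let $N=\lceil(k+2)\log_2(1/t)\rceil$. Let $X_t\subset X$ be the set on which
\[
 |\omega(x,y,y')|\le t^{-1/2}\qquad\text{for all }x\in S^{2N+3},\ y,y'\in xS .
\]
These triples lie in finitely many $\Gamma$-orbits, and $\omega$ has moments of all orders. Hence $\nu(X\setminus X_t)\le C_m|S|^{2N}t^m$ for every $m$. Since $C^N$ is bounded by a power of $1/t$, we have
\begin{equation}\label{bad}
 C^N\nu(X\setminus X_t)=O(t^{k+1})\qquad\text{for every constant }C .
\end{equation}

Using the twisted product and suppressing $z$, put
\[
 q=1-wu,\qquad p=1-uw,\qquad v=\sum_{m<N}q^mw,\qquad F(z)=\tau(v\,Du).
\]
Then $vu=1-q^N$ and $uv=1-p^N$. For either derivation $Y\in\{\partial_z,D\}$, it follows that
\[
 Yv=-v\,(Yu)\,v+R_Y,\qquad R_Y=(Yv)\,p^N-Y(q^N)\,v .
\]
Since $\tau$ is a trace and $\tau\circ D=0$, the main terms cancel in the derivative of $F$:
\[
 F'(z)=\tau(\partial_zv\,Du-Dv\,\partial_zu)=\tau(R_{\partial_z}Du-R_D\,\partial_zu).
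\]

Each $R_Y$ is a sum of $O(N^2)$ words of length at most $2N+1$. Each word contains at least $N-1$ letters $p$ or $q$, and at most two other letters, taken from $w$, $Yw$ and $Yq$. All letters have operator norm at most $C$. Apply such a word to a vector supported in $S$. All intermediate vectors are supported in $S^{2N+3}$. On $X_t$, and for $\sqrt t\le\delta$, Lemma \ref{local} shows that each letter $p$ or $q$ decreases the norm by a factor of at least two. Moreover, $Du$ and $\partial_zu$ have trace class entries.

Thus $X_t$ contributes at most $CN^22^{-N}$ to $|F'(z)|$, and its complement contributes at most $C^N\nu(X\setminus X_t)$. As $F(0)=0$, we conclude from \eqref{bad} that
\begin{equation}\label{small}
 F(1)=O(t^{k+1}).
\end{equation}

At $z=1$, the element $w$ is the inverse of $u$ for the untwisted product. So on $X_t$ the entries $q(x,y)$ with $x\in S^{2N+3}$ have norm at most $C\sqrt t$. The contribution of $X_t$ to $\tau(q^mw\,Du)$ is therefore at most $C(C\sqrt t)^m$ for $m<N$. Using \eqref{bad} again for the complement, we get
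\[
 F(1)=\sum_{m\le2k+1}\tau(q^mw\,Du)+O(t^{k+1}).
\]
The finite sum is a linear combination of functions $\E\,e^{itf}$ with $f\in L$, so it is smooth in $t$. In the formal twisted algebra, $q$ is divisible by $t$ and the inverse of $u$ is $\sum_mq^mw$. Hence, up to order $k$, the Taylor series of this sum is the formal series $\tau_c(\theta)$ with $t$ replaced by $it$.

By \eqref{small}, the coefficient of $t^k$ in $\tau_c(\theta)$ vanishes. By Proposition \ref{streda}, this contradicts Proposition \ref{reduce}(a).
\end{proof}

\section{The reduced group $C^*$-algebra}\label{reduced}

The sums of squares used in Lemma \ref{local} are not available for the reduced norm. We replace them by a growth condition, which also gives access to one more degree.

\begin{thm}\label{red}
Let $G$ be a countable group. If $x\in K_*(BG)\otimes\Q$ is detected by a class in $\cS^*(G)$, then
\[
 \mu_{red}(x)\neq0\in K_*(C^*_{red}G)\otimes\Q .
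\]
\end{thm}

In particular, no cocycle which detects the class killed in \cite{OA2} has subexponential growth.

\begin{cor}\label{norm}
Let $G$ be a countable group and $j\le3$. If the component of $\ch x$ in $H_j(G;\R)$ has positive simplicial norm, then $\mu_{red}(x)\neq0$. For a manifold $M$, every class in $H_j(M;\Q)$ of positive simplicial norm has infinite $K$-area and non-zero image under $\alpha_{red}$.
\end{cor}

\begin{proof}
A class of positive simplicial norm pairs non-trivially with a bounded cocycle, and the classifying map of $M$ preserves the norm \cite{Gr82}. Bounded cocycles of degree at most three represent classes in $\cS^*(G)$. Now apply Theorem \ref{red} and \eqref{karea}.
\end{proof}

The estimate which makes degree three possible is elementary.

\begin{lem}\label{cs}
Let $V$ and $W$ be bounded operators on $\ell^2(\Gamma;H)$, let $a,a'\in\cL$, and let $s,y\in\Gamma$. Then
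\[
 \sum_{x\in\Gamma}\big|\tr\big(V(1,x)\,a\,W(xs,y)\,a'\big)\big|\le\|V\|\,\|W\|\,\|a\|_1\|a'\|_1,
\]
where $\|\cdot\|_1$ is the trace norm.
\end{lem}

\begin{proof}
By the singular value decomposition we may assume that $a=\langle\cdot,\xi'\rangle\xi$ and $a'=\langle\cdot,\zeta'\rangle\zeta$ for unit vectors $\xi,\xi',\zeta,\zeta'$. The trace is then $\langle V(1,x)\xi,\zeta'\rangle\langle W(xs,y)\zeta,\xi'\rangle$. We have
\[
 \sum_x\|V(1,x)^*\zeta'\|^2\le\|V\|^2,\qquad\sum_x\|W(xs,y)\zeta\|^2\le\|W\|^2 .
\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Suppose that the theorem fails, and take $\Gamma$, $u$, $u(z)$, $c$, $\omega$ and $k$ from Proposition \ref{reduce}(b). Let $S\ni1$ be a finite symmetric set containing the supports of all $u(z)$. Choose a bounded convex open neighbourhood $U\subset\C$ of $[0,1]$ such that $u(z)$ is invertible on $\ell^2(\Gamma;H)$ for all $z\in\overline U$. Constants denoted by $C$ are independent of $z\in U$, of the point of $X$, and of the integer $r$ below.

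In the formal twisted algebra of Section \ref{twist}, we have $dv=-\theta v$, so $-\theta^3=v\,du\,dv\,du$. In terms of \eqref{gauge}, this means that
\begin{equation}\label{bubble}
 -\tau_c(\theta^3)=\E\sum_{x_1,x_2,x_3}c(x_1,x_2,x_3,1)\,
 \tr\big(\tilde v(1,x_1)\,\tilde u(x_1,x_2)\,\tilde v(x_2,x_3)\,\tilde u(x_3,1)\big).
\end{equation}
This formula applies to the unit $u$, and also to $u(z)$ regarded as a formal power series in $z$. It need not converge for other values of $z$, so we truncate it.

For $r\geq1$, put $\beta_r(x,y)=\omega(1,x,y)$ if $x,y\in S^r$, and $\beta_r(x,y)=0$ otherwise. Define
\[
 u_r(z)(x,y)=e^{t\beta_r(x,y)}u(z)(x,y).
\]
At almost every point of $X$, this is a formal power series in $t$ whose coefficients are bounded operators on $\ell^2(\Gamma;H)$. Its constant term is $u(z)$. For $z\in U$ it therefore has an inverse $v_r(z)$ of the same kind. Let $\varphi_r(z)$ be the coefficient of $t^k$ in the right-hand side of \eqref{bubble}, with $\tilde u$ and $\tilde v$ replaced by $u_r(z)$ and $v_r(z)$, and with the sum restricted to $x_1,x_2,x_3\in S^r$.

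This coefficient is the expectation of a polynomial in finitely many random variables from $L$, and the coefficients of that polynomial are holomorphic in $z$. Hence $\varphi_r$ is holomorphic on $U$. We establish three properties of these functions.

\smallskip
{\em First, $\varphi_r$ vanishes to order greater than $r$ at $z=0$.} The element $u(z)-1$ is divisible by $z$. Thus each term in the coefficient of $z^m$ comes from a path which starts at $1$ and makes at most $m$ steps in $S$. For $m\le r$, such a path stays in $S^r$ and is not affected by the truncation. So this coefficient agrees with the corresponding one in \eqref{bubble}, which is zero by Lemma \ref{formal}.

\smallskip
{\em Second, $\varphi_r(1)$ is a non-zero number independent of $r$ for large $r$.} At $z=1$, the untwisted inverse has finite support. The coefficients of $t^0,\dots,t^k$ in $v_r(1)$ are sums of products of this inverse and of coefficients of $u_r(1)$, with a bounded number of factors. So again the truncation has no effect when $r$ is large. Then $\varphi_r(1)$ is the coefficient of $t^k$ in $-\tau_c(\theta^3)$, which is non-zero by Propositions \ref{streda} and \ref{reduce}(b).

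\smallskip
{\em Third, $\sup_U|\varphi_r|=O(e^{\epsilon r})$ for every $\epsilon>0$.} Let $m_r$ be the maximum of the random variables $1$, $|\omega(1,x_1,x_2)|$ and $|c(x_1,x_2,x_3,1)|$, for $x_1,x_2,x_3\in S^r$. For $l\le k$, the coefficients of $t^l$ in $u_r(z)$ and $v_r(z)$ have operator norm at most $Cm_r^l$.

Since $c$ is alternating, only terms with $x_2=x_1s$ and $x_3=s'^{-1}$, where $s,s'\in S\setminus\{1\}$, contribute to the sum. The coefficient of $t^l$ in each of the two entries of $u_r(z)$ is then a scalar of modulus at most $m_r^l$ times a trace class coefficient of $u(z)$. Applying Lemma \ref{cs} to the sum over $x_1$, for each $s$ and $s'$, gives
\[
 \sup_U|\varphi_r|\le C\,\E(m_r^{k+1}).
\]
Let $g_p(r)$ be the largest $L^p$-norm of the variables which define $m_r$. There are at most $3|S|^{3r}$ of these variables. For $p\geq k+1$ we therefore have
\[
 \E(m_r^{k+1})\le\|m_r\|_p^{k+1}\le\big(3|S|^{3r}\big)^{(k+1)/p}g_p(r)^{k+1}.
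\]
Each $g_p$ grows subexponentially, and $p$ can be taken arbitrarily large. This proves the third property.

\smallskip
Now let $\psi$ be a biholomorphic map from $U$ to the unit disc with $\psi(0)=0$. By the first property and the Schwarz lemma,
\[
 |\varphi_r(1)|\le|\psi(1)|^r\sup_U|\varphi_r| .
\]
Since $|\psi(1)|<1$, the third property shows that the right-hand side tends to zero. This contradicts the second property.
\end{proof}

\section{Aspherical manifolds of dimension four}\label{four}

In dimension four, Poincar\'e duality pairs cohomology of degree two with itself, for any orthogonal coefficients. This brings the fundamental class within reach of Theorem \ref{max}.

\begin{thm}\label{asph}
Let $M$ be an oriented aspherical four-manifold. Suppose that $\chi(M)>0$, or that some finite cover of $M$ has positive second Betti number. Then the fundamental class of $M$ has infinite $K$-area. If $M$ is spin, its Rosenberg index in $K_0(C^*_{max}\pi_1(M))$ is non-zero.
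\end{thm}

\begin{proof}
Put $G=\pi_1(M)$. The $L^2$-Betti numbers of $M$ in degrees $0$ and $4$ vanish, since $G$ is infinite. Their alternating sum is $\chi(M)$, so $b_2^{(2)}(M)\geq\chi(M)$; see \cite[Chapter 1]{Lu}. If $\chi(M)>0$, there is thus a non-zero harmonic two-form $a$ on $M$ with values in the flat bundle associated with $V=\ell^2(G;\R)$. Under the other hypothesis, the same holds for a finite dimensional permutation representation $V$.

The Hodge dual $\star a$ is closed as well. Both forms define classes in $H^2(M;V)=H^2(G;V)$, and
\[
 \int_M\langle a\wedge\star a\rangle=\|a\|^2>0 .
\]
By Example \ref{gauss}, we have $H^4(G;\R)\subset\cP^*(G)$. The theorem follows from Corollary \ref{maxcor}.
\end{proof}

This applies to all aspherical rational homology four-spheres, for which the subring used in \cite{HS} consists of the constants. Examples were constructed in \cite{RT}.

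The Singer conjecture in dimension four, proved in \cite{OA3}, implies that $\chi(M)\geq0$ for every aspherical four-manifold. In a case not covered by Theorem \ref{asph}, every finite cover of $M$ therefore has $\chi=0$ and $b_2=0$. It then has the rational homology of $S^1\times S^3$.

For the reduced algebra we need to control the growth of cocycles. Say that a finite aspherical complex has {\em polynomial fillings} if there is a constant $C$ with the following property: in its universal cover, every integral cellular cycle of dimension one or two, of $\ell^1$-norm $\lambda$, bounds an integral chain of $\ell^1$-norm at most $C\lambda^C$.

\begin{thm}\label{poly}
Let $G$ be the fundamental group of a finite aspherical complex with polynomial fillings. Suppose that this complex has dimension at most three, or that it is an oriented four-manifold. Then
\[
 \mu_{red}:K_*(BG)\otimes\Q\to K_*(C^*_{red}G)\otimes\Q
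\]
is injective.
\end{thm}

\begin{proof}
We construct an equivariant chain map from the homogeneous bar complex of $G$ to the cellular chain complex of the universal cover. Send the elements of $G$ to the orbit of a vertex, and pairs of elements to shortest edge paths. For triples and quadruples, choose fillings of minimal norm. In higher degrees choose arbitrary fillings. These choices can be made equivariantly, since $G$ acts freely on tuples. In degrees $j\le3$, the image of $(x_0,\dots,x_j)$ has norm bounded by a polynomial in the diameter of this tuple.

Pulling back cellular cocycles and antisymmetrizing shows that every class in $H^j(G;V)$, for $j\le3$ and any orthogonal representation $V$, is represented by a cocycle of polynomial growth. In particular $H^{\le3}(G;\R)\subset\cS^*(G)$.

It remains to consider $H^4(G;\R)$ for a four-manifold $M$. If $b_1(M)>0$, then by Poincar\'e duality this group is generated by the product of a class of degree one and a class of degree three. If $b_1(M)=0$, then $\chi(M)\geq2$, and the proof of Theorem \ref{asph} gives a generator which is the pairing of two classes in $H^2(G;\ell^2(G;\R))$. In both cases the generator lies in $\cS^*(G)$.

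Thus $\cS^*(G)=H^*(G;\R)$, and Theorem \ref{red} applies to every non-zero class.
\end{proof}

If the Laplacian on $L^2$-forms of the universal cover is invertible in all degrees, then the index of the signature operator in $K_*(C^*_{red}G)$ vanishes; see \cite{Lo} and \cite[Chapter 12]{Lu}. This gives the following case of the zero-in-the-spectrum conjecture.

\begin{cor}
Let $M$ be an oriented aspherical four-manifold with polynomial fillings. For every Riemannian metric on $M$, zero lies in the spectrum of the Laplacian on $L^2$-forms of the universal cover.
\end{cor}

The proof of Theorem \ref{red} stops at degree three for a definite reason. In degree five, the analogue of \eqref{bubble} contains the inverse three times, and Lemma \ref{cs} no longer controls the sum. We leave the following questions open.

\begin{quest}
Does every homology class of positive simplicial norm have infinite $K$-area? Does it have non-zero image under $\alpha_{red}$?
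\end{quest}

\begin{quest}
Does the fundamental class of every oriented aspherical four-manifold have infinite $K$-area?
\end{quest}

\end{document}
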